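\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\vol}{vol}

\title{On Einstein metrics and simplicial volumes of surface bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for any fiber and base genus at least $2$, infinitely many
surface bundles over surfaces admit Einstein metrics but no complex
structures, and that their simplicial volumes tend to the value they would
have if they were real hyperbolic.
\end{abstract}

\maketitle

The simplicial volume $\|M\|$ of a closed oriented manifold is the infimum of
the $l^1$ norms of its real fundamental cycles~\cite{gromov}. For a hyperbolic
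$n$-manifold it equals $\vol(M)/v_n$, where $v_n$ is the largest volume of a
geodesic simplex in $\HH^n$, attained by the regular ideal simplex~\cite{HM}.
In dimension four the Gauss--Bonnet theorem turns this into
\begin{equation}\label{hyp}
\|M\|=\frac{4\pi^2}{3v_4}\,\chi(M)\approx 48.9\,\chi(M) \ .
\end{equation}

By a surface bundle we mean the total space $X$ of an oriented bundle whose
fiber $F$ and base $B$ are closed oriented surfaces of genus at least $2$.
Hoster and Kotschick~\cite{HK} proved that $\|X\|\geq\|F\|\cdot\|B\|=4\chi(X)$.
Bucher~\cite{bucher} sharpened this to $\|X\|\geq 6\chi(X)$, with equality for
products. In the other direction, Hoster and Kotschick found a universal
constant $c$ such that
\begin{equation}\label{upper}
\|X\|\leq c\cdot\|F\|\cdot\|B\|
\end{equation}
whenever $X$ admits an Einstein metric. The same hypothesis occurs in
Kotschick's work on signatures~\cite{map}. It holds for complex surface
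bundles, by the theorem of Aubin and Yau, and we know of no other example in
the literature.

This raises two questions. Does the Einstein hypothesis go beyond the complex
case? And how large must $c$ be? Both are related to the open problem of
whether a surface bundle can be real hyperbolic, for such a bundle would be
Einstein, would not be complex, and would satisfy~\eqref{hyp}. The expected
answer to that problem is negative, because of a conjectured vanishing of
Seiberg--Witten invariants~\cite{reid}, although Kent and Leininger~\cite{KeL}
have constructed atoroidal surface bundles.

We construct non-complex Einstein surface bundles for all genera
(Theorem~\ref{t:einstein}), and show that $c$ is at least as large as a
hyperbolic example would force it to be (Corollary~\ref{c:volume}). There are
two points to the proof. The first is that surface bundles occur as
arbitrarily long Dehn fillings of a cusped hyperbolic $4$-manifold. The second
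is that simplicial volume converges under Dehn filling
(Theorem~\ref{t:limit}). The hyperbolic manifold we use comes from work of
Martelli~\cite{martelli}, and the analysis producing Einstein metrics on Dehn
fillings is due to Anderson~\cite{anderson} and Bamler~\cite{bamler}.

We recall their result first. Let $N$ be a complete oriented hyperbolic
$n$-manifold of finite volume, $n\geq 3$, all of whose cusps are tori. Removing
disjoint horospherical cusp neighborhoods leaves a compact manifold bounded by
flat tori. A \emph{slope} is a primitive element of the fundamental group of
one of these tori, and its length is that of the closed geodesics representing
it. Given a slope on each torus, the \emph{Dehn filling} is obtained by
attaching a copy of $T^{n-2}\times D^2$ to each torus, by an affine map sending
$\partial D^2$ to the slope. For $n=4$ any gluing diffeomorphism with the same
slope gives the same manifold, since diffeomorphisms of $T^3$ are isotopic to
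linear ones. The theorem of Anderson and Bamler says:
\begin{itemize}
\item[(AB)] \emph{If all the slopes are sufficiently long, the Dehn filling
carries a metric with $\operatorname{Ric}=-(n-1)g$. As the length of the
shortest slope tends to infinity, these metrics converge to the hyperbolic
metric of $N$ in the pointed Gromov--Hausdorff sense.}
\end{itemize}

Our bundles are obtained by surgery on the following link of tori.

\begin{ex}\label{e:link}
Let $\Pi$ be a right-angled hyperbolic pentagon with consecutive edges $e_i$,
$i\in\Z/5$. Give $e_0,\ldots,e_4$ the colors $1,2,1,2,3$. Take eight copies of
$\Pi$ indexed by $(\Z/2)^3$, and glue two copies along their edges of color $m$
when their indices differ exactly in the $m$-th coordinate. The result is a
closed orientable hyperbolic surface $\Sigma$ of genus $2$, in which the
preimage of each edge is a union of disjoint simple closed geodesics. The edges
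other than $e_0$ carry all three colors, so the preimage of $e_0$ has connected
complement. In particular its components are non-zero in $H_1(\Sigma;\R)$.

Given $g,h\geq 2$, choose connected coverings $F\to\Sigma$ and $B\to\Sigma$ of
degrees $g-1$ and $h-1$. Let $a_i\subset F$ be the preimage of $e_{2i}$, and
let $b_i\subset B$ be the preimage of $e_i$. For $i\neq j$, the multicurves
$b_i$ and $b_j$ meet only if $j=i\pm1$, whereas $a_i$ and $a_j$ meet only if
$j=i\pm2$. Therefore
$$
L=\bigcup_{i\in\Z/5}a_i\times b_i\subset F\times B
$$
is a disjoint union of tori with trivial normal bundles.
\end{ex}

Martelli~\cite{martelli} found that a product of two surfaces of genus $2$
contains a link of tori with hyperbolic complement. The next statement is a
form of his observation. We include a proof, because the position of the tori
is essential for us.

\begin{prop}\label{p:link}
The manifold $N=(F\times B)\setminus L$ has a complete hyperbolic metric of
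volume $\frac{4\pi^2}{3}\chi(F)\chi(B)$, all of whose cusps are tori.
\end{prop}
\begin{proof}
Passing to coverings, it suffices to treat $F=B=\Sigma$. We use the
right-angled polytope $P\subset\HH^4$ of volume $\pi^2/12$ which is
combinatorially dual to the rectified $4$-simplex, see~\cite{RT,PV}. Its ten
facets are labeled by the two-element subsets of $\Z/5$. For each $m\in\Z/5$ it
has a finite vertex, lying on the four facets whose labels contain $m$, and an
ideal vertex, lying on the six facets whose labels avoid $m$. The link of an
ideal vertex is a cube, in which opposite faces have disjoint labels.

The facets of $\Pi\times\Pi$ are $U_i=\Pi\times e_i$ and
$V_i=e_{2i}\times\Pi$. Label them by
$$
U_i\longmapsto\{i,i+1\} \ ,\qquad V_i\longmapsto\{i+2,i+4\} \ .
$$
The five squares $S_i=U_i\cap V_i$ are pairwise disjoint. Truncating
$\Pi\times\Pi$ along $S_i$ creates a cubical facet, whose pairs of opposite
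faces lie on
$$
(U_i,V_i) \ ,\qquad (U_{i-1},U_{i+1}) \ ,\qquad (V_{i-2},V_{i+2}) \ .
$$
These six facets have as labels all the two-element sets avoiding $i+3$, and
the labels within each pair are disjoint. The squares contain twenty of the
twenty-five vertices of $\Pi\times\Pi$. The other five are the points
$$
U_{m-1}\cap U_m\cap V_{m-2}\cap V_{m+1} \ ,
$$
and here the four labels are those containing $m$. Thus $\Pi\times\Pi$
truncated along the $S_i$ has the same incidences between vertices and facets
as $P$ truncated at its ideal vertices. The two polytopes are therefore
combinatorially equivalent.

Now $\Sigma\times\Sigma$ is glued from $64$ copies of $\Pi\times\Pi$, using
three colors for the $U_i$ and three more for the $V_i$, and $L$ is the
preimage of the $S_i$. Glue $64$ copies of $P$ by the same rule. As $P$ is
right-angled and adjacent facets have different colors, this gives a complete
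hyperbolic manifold of volume $64\cdot\pi^2/12=\frac{4\pi^2}{3}\chi(\Sigma)^2$.
The combinatorial equivalence induces a PL homeomorphism from its compact core
to the exterior of $L$. In dimension four, PL homeomorphic smooth manifolds are
diffeomorphic. Finally, the exterior of $L$ is bounded by $3$-tori.
\end{proof}

Long fillings of $N$ can be chosen so as to preserve the projection to $B$:

\begin{thm}\label{t:einstein}
For all $g,h\geq 2$ there is a sequence of surface bundles $X_k$ with fiber
genus $g$ and base genus $h$, with the following properties.
\begin{enumerate}
\item The $X_k$ are Dehn fillings of $N$, and the lengths of all the filling
slopes tend to infinity.
\item Each homotopy type occurs only finitely often among the $X_k$.
\item For large $k$, the manifold $X_k$ admits an Einstein metric, and is not
homotopy equivalent to any compact complex surface.
\end{enumerate}
\end{thm}
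\begin{proof}
For each component $\alpha$ of an $a_i$, and each component $\beta$ of a $b_i$,
choose annular neighborhoods $A(\alpha)$ and $A(\beta)$, so thin that disjoint
curves have disjoint neighborhoods. Let $t_i$ be the product of the
right-handed Dehn twists along the components of $a_i$, supported in the
interiors of the $A(\alpha)$. Choose a co-orientation for each $\beta$; we shall
restrict this choice below.

Cut $F\times B$ along the hypersurfaces $F\times b_i$, and reglue so that
crossing $b_i$ in the positive direction changes the fiber coordinate by
$t_i^k$. The multicurves $b_i$ and $b_j$ cross only if $j=i\pm1$, and then
$t_i$ and $t_j$ have disjoint supports. The gluing maps around a crossing point
therefore compose to $t_i^kt_j^kt_i^{-k}t_j^{-k}=\mathrm{id}$. We obtain a
smooth oriented bundle $X_k\to B$ with fiber $F$. It has a section, given by
any point of $F$ outside the annuli.

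To prove (1), consider the blocks $Q=A(\alpha)\times A(\beta)$ with
$\alpha\subset a_i$ and $\beta\subset b_i$. They are pairwise disjoint and form
a tubular neighborhood of $L$. Outside them all gluing maps are the identity,
so $X_k$ contains the exterior of $L$. Inside $Q$ only the regluing along
$\beta$ has any effect, since $t_{i\pm1}$ is the identity on $A(\alpha)$.

Use coordinates $(\theta,s)$ on $A(\alpha)$ and $(\varphi,u)$ on $A(\beta)$,
with $\theta,\varphi\in\R/\Z$ and $s,u\in[-1,1]$. Up to the choice of signs,
the regluing along $u=0$ is by
$$
(\theta,s)\longmapsto(\theta+k\rho(s),s) \ ,
$$
where $\rho=0$ near $s=-1$ and $\rho=1$ near $s=1$. The functions $s$,
$\varphi$, $u$, together with the function equal to $\theta$ for $u<0$ and to
$\theta-k\rho(s)$ for $u>0$, identify the reglued block with
$T^2\times[-1,1]^2$. The boundary of a disk $\{*\}\times[-1,1]^2$ runs once
around the square in the $(s,u)$-plane. Its original $\theta$-coordinate is
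constant in $\R/\Z$ along three sides, and winds $k$ times along the side
$u=1$. The filling slope is thus $\mu\pm k\alpha$, where $\mu$ is the meridian
of $\alpha\times\beta$ in $F\times B$. The lengths of these slopes tend to
infinity.

To prove (2), we look at $H_1(X_k;\Z)$. Because there is a section, this group
is $H_1(B;\Z)\oplus C_k$, where $C_k$ is the group of coinvariants of the
monodromy on $H_1(F;\Z)$. The twist $t_i$ acts as $1+n_i$, where
$$
n_i(x)=\sum_{\alpha\subset a_i}\langle x,\alpha\rangle\,\alpha
$$
for a suitable sign convention in the intersection pairing. As $n_i^2=0$, the
map $t_i^{\pm k}$ acts as $1\pm kn_i$. So the monodromy is trivial modulo $k$,
and $C_k/kC_k\cong(\Z/k)^{2g}$. Moreover, the monodromy along a fixed loop
$\gamma$ is a polynomial in $k$, with linear coefficient
\begin{equation}\label{linear}
\sum_i(\gamma\cdot b_i)\,n_i \ ,
\end{equation}
where $\gamma\cdot b_i$ counts crossings using the co-orientations.

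By Example~\ref{e:link}, the components of $a_0$ and of $b_0$ are non-zero in
real homology. Hence $n_0\neq 0$, because
$\langle x,n_0x\rangle=\sum_\alpha\langle x,\alpha\rangle^2$, and we can choose
$\gamma$ to have non-zero intersection number with a component $\beta$ of
$b_0$. Reversing the co-orientation of $\beta$ changes~\eqref{linear} by a
non-zero multiple of $n_0$. We may therefore fix the co-orientations so
that~\eqref{linear} is non-zero. For large $k$ the monodromy then acts
non-trivially on $H_1(F;\Z)$, so that $C_k$ has rank less than $2g$. Together
with $C_k/kC_k\cong(\Z/k)^{2g}$, this shows that the torsion subgroup of
$H_1(X_k;\Z)$ has order at least $k$. This proves (2).

The Einstein metrics in (3) exist by (1) and (AB). By Novikov additivity $X_k$
has the same signature as $F\times B$, namely zero. A compact complex surface
homotopy equivalent to $X_k$ would thus be aspherical, with
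$$
c_2=\chi(F)\chi(B)>0 \qquad\text{and}\qquad c_1^2=2c_2 \ .
$$
By the Enriques--Kodaira classification it would be minimal and of general
type~\cite{BHPV}. Such surfaces with given Chern numbers have only finitely
many diffeomorphism types~\cite{gieseker}. By (2), this leaves only finitely
many possible values of $k$.
\end{proof}

Monodromies in which intersecting curves of the base give commuting mapping
classes appear in the work of Crisp and Wiest~\cite{CW} and of Clay, Leininger
and Mangahas~\cite{CLM}. The regluings above are Luttinger surgeries,
cf.~\cite{ADK}.

\begin{cor}\label{c:symplectic}
There are infinitely many homotopy types of closed symplectic $4$-manifolds,
all with $c_1^2=8$ and $c_2=4$, which admit Einstein metrics but are not
homotopy equivalent to complex surfaces.
\end{cor}
\begin{proof}
Take $g=h=2$ in Theorem~\ref{t:einstein}. Surface bundles are symplectic by
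Thurston's construction~\cite{thurston}.
\end{proof}

The sign of the Einstein constant matters here. LeBrun~\cite{lebrun} proved
that a closed symplectic $4$-manifold admitting an Einstein metric of
non-negative scalar curvature is diffeomorphic to a K\"ahler surface. Our
metrics are, instead, close to having constant curvature:

\begin{cor}\label{c:weyl}
The Einstein metrics $g_k$ on $X_k$ given by \textup{(AB)} satisfy
$$
\vol(X_k,g_k)\longrightarrow\frac{4\pi^2}{3}\chi(F)\chi(B)
\qquad\text{and}\qquad
\int_{X_k}|W_{g_k}|^2\longrightarrow 0 \ ,
$$
where $W$ denotes the Weyl tensor.
\end{cor}
\begin{proof}
The scalar curvature is $-12$, so the Gauss--Bonnet formula reads
$$
8\pi^2\chi(F)\chi(B)=\int_{X_k}|W_{g_k}|^2+6\vol(X_k,g_k) \ .
$$
By Proposition~\ref{p:link} the left-hand side is $6\vol(N)$. Pointed
convergence to $N$ implies convergence of the volumes of balls~\cite{colding},
whence $\liminf\vol(X_k,g_k)\geq\vol(N)$. Both claims follow.
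\end{proof}

An Einstein metric on a surface bundle with $W=0$ would be hyperbolic. So a
proof that hyperbolic surface bundles do not exist cannot proceed by a uniform
lower bound for $\int|W|^2$, even when the genera are fixed.

\begin{rem}
For large $k$, Schroeder's cusp closing theorem~\cite{schroeder} also gives
$X_k$ a metric of non-positive sectional curvature, unlike the bundle of
Kapovich and Leeb~\cite{KL}. By~\cite{osin}, the group $\pi_1(X_k)$ is
hyperbolic relative to subgroups isomorphic to $\Z^2$. As it is torsion-free,
its non-trivial elements have abelian centralizers. It follows that the
monodromy is injective, for an element of its kernel has a lift commuting with
$\pi_1(F)$. Hierarchically hyperbolic surface-by-surface groups with injective
monodromy were recently obtained by a different method in~\cite{DDLRS}.
\end{rem}

We now come back to the simplicial volume. Fujiwara and Manning~\cite{FM2}
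proved that a Dehn filling of a hyperbolic $n$-manifold $N$, along slopes of
length greater than $2\pi$, has simplicial volume at most $\vol(N)/v_n$. They
conjectured that the simplicial volumes of fillings accumulate at this value.
We prove this in all dimensions. For the spherical volume, an analogous result
is due to Song~\cite{song}.

\begin{thm}\label{t:limit}
Let $N$ be a complete oriented hyperbolic $n$-manifold of finite volume with
toral cusps, $n\geq 3$. If $X_k$ is a sequence of Dehn fillings of $N$ in which
the length of the shortest slope tends to infinity, then
$$
\lim_{k\to\infty}\|X_k\|=\frac{\vol(N)}{v_n} \ .
$$
\end{thm}
\begin{proof}
By~\cite{FM2}, only the lower bound is needed. Fix a smooth function
$\phi\colon N\to[0,1]$ with compact support, and put $\omega=\phi\,d\!\vol$. We
shall construct bounded cocycles $\Omega_k$ on $X_k$ with
\begin{equation}\label{goal}
\langle\Omega_k,[X_k]\rangle=\int_N\omega
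\qquad\text{and}\qquad
\limsup_{k\to\infty}\|\Omega_k\|_\infty\leq v_n \ .
\end{equation}
This gives $\liminf\|X_k\|\geq v_n^{-1}\int_N\omega$, and the theorem follows
on letting $\phi$ increase to $1$.

We begin by coning off the universal covering of $X_k$, in the manner
of~\cite{FM1}. Fix a smooth function $f$ on $[0,2]$ with $f''>0$ on $(0,2]$,
such that $f(r)=\lambda\sinh r$ near $0$ for some $\lambda>0$, and
$f(r)=e^{r-2}$ near $2$. There is a constant $0<\kappa\leq 1$ with
$f''\geq\kappa^2f$ and $f'\geq\kappa f$. For large $k$, let $N_k$ be obtained
by truncating each cusp of $N$ at the torus on which the filling slope has
length $2\pi/\lambda$. The $N_k$ exhaust $N$, and $X_k$ is the union of $N_k$
and copies of $T^{n-2}\times D^2$.

For large $k$ the cores $T^{n-2}\times\{0\}$ are $\pi_1$-injective, since they
are totally geodesic in a metric of non-positive curvature~\cite{schroeder}.
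The preimage of each $T^{n-2}\times D^2$ in the universal covering
$\widetilde X_k$ thus consists of copies of $\R^{n-2}\times D^2$. Each copy is
bounded by a flat cylinder $E=\R^{n-2}\times S^1$ of circumference
$2\pi/\lambda$. Collapse each $\R^{n-2}\times\{0\}$ to a point, and give the
resulting cone on $E$ the metric
$$
dr^2+f(r)^2g_E \ ,\qquad 0\leq r\leq 2 \ .
$$
This fits smoothly with the hyperbolic metric on the preimage of $N_k$. We get
a complete simply connected length space $Y_k$ with an isometric action of
$\pi_1(X_k)$, and an equivariant locally Lipschitz map
$p\colon\widetilde X_k\to Y_k$.

Away from the cone points, the sectional curvatures are at most $-\kappa^2$.
Near a cone point, $Y_k$ is the hyperbolic cone over a flat cylinder of
circumference $2\pi$. This cylinder is $\mathrm{CAT}(1)$, so the cone is
$\mathrm{CAT}(-1)$ by \cite[II.3.14]{BH}. By the Cartan--Hadamard theorem
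\cite[II.4.1]{BH}, the space $Y_k$ is $\mathrm{CAT}(-\kappa^2)$.

Points $x_0,\ldots,x_j$ in $Y_k$ span a Lipschitz straight simplex, defined
inductively as the geodesic cone with apex $x_j$ over the straight simplex
spanned by $x_0,\ldots,x_{j-1}$. The form $\omega$ lifts to an invariant closed
form on $Y_k$, again denoted by $\omega$. The distance from its support to the
attached cones tends to infinity with $k$. For a singular $n$-simplex $\tau$ of
$X_k$ with lift $\tilde\tau$, let $\Omega_k(\tau)$ be the integral of $\omega$
over the straight simplex with the same vertices as $p\circ\tilde\tau$. By
Stokes's theorem this is a cocycle. Applying the equivariant geodesic homotopy
to a smooth fundamental cycle gives the first assertion in~\eqref{goal}.

To estimate $\Omega_k$, we reparametrize the straight simplex with vertices
$x_0,\ldots,x_n$. Let $\Phi^s_x(y)$ be the point of the segment $[y,x]$ at
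distance $\min\{s,d(y,x)\}$ from $y$. This is $1$-Lipschitz in $s$ and, by
comparison with the Euclidean plane, in $y$. Let $\gamma\colon\R\to Y_k$
parametrize $[x_0,x_1]$ by arclength, be constant beyond the endpoints, and
have $\gamma(0)$ closest to $x_2$. For
$s=(s_1,\ldots,s_n)\in D=\R\times[0,\infty)^{n-1}$ put
$$
y_1=\gamma(s_1) \ ,\qquad y_j=\Phi^{s_j}_{x_j}(y_{j-1}) \ ,\qquad
\sigma(s)=y_n \ .
$$
Call $s$ \emph{active} if $s_1$ is interior to the interval on which $\gamma$
moves, and $0<s_j<d(y_{j-1},x_j)$ for all $j\geq 2$. On the set of active
points, $\sigma$ differs from the usual parametrization of the straight simplex
by a triangular, locally bi-Lipschitz change of variables. Off this set
$\sigma^*\omega$ vanishes almost everywhere, because one of the partial
derivatives does. The integral of $\omega$ over the simplex is therefore
$\pm\int_D\sigma^*\omega$. We claim that, almost everywhere,
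\begin{equation}\label{decay}
|\sigma^*\omega|(s)\leq 2\exp\bigl(-\kappa\max_j|s_j|\bigr) \ .
\end{equation}

Let $s$ be an active point at which $\sigma$ is differentiable, with
$\sigma(s)$ in the support of $\omega$. All partial derivatives of $\sigma$
have length at most $1$. For $j\geq 2$, increase $s_{j-1}$ by a small
$\delta>0$. This moves $y_{j-1}$ by at most $\delta$. Change $s_j$ by at most
$\delta$, so as to keep $d(y_j,x_j)$ fixed. Comparison with the plane of
curvature $-\kappa^2$, using
$$
\frac{\sinh\kappa(d-s_j)}{\sinh\kappa d}\leq e^{-\kappa s_j} \ ,
\qquad d=d(y_{j-1},x_j) \ ,
$$
shows that $y_j$ moves by at most $e^{-\kappa s_j}\delta+o(\delta)$. The later
points $y_{j+1},\ldots,y_n$ move no further than $y_j$ does. Letting
$\delta\to0$ along a subsequence, we find $u\in[-1,1]$ with
$$
|\partial_{j-1}\sigma+u\,\partial_j\sigma|\leq e^{-\kappa s_j} \ .
$$
Hence the Jacobian of $\sigma$ at $s$ is at most $e^{-\kappa s_j}$.

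Next suppose $s_1\neq 0$, and let $\vartheta$ be the comparison angle at $y_1$
of the triangle with vertices $y_1,\gamma(0),x_2$. If $x_2=\gamma(0)$, then
$\vartheta=0$. Otherwise the comparison angle at $\gamma(0)$ is at least
$\pi/2$, by the choice of $\gamma(0)$, and $\vartheta$ is at most the angle of
parallelism. In either case
$$
\vartheta\leq 2\arctan e^{-\kappa|s_1|}\leq 2e^{-\kappa|s_1|} \ .
$$
Moving $y_1$ a distance $\delta$ towards $\gamma(0)$, or towards $x_2$, gives
two points at most $\vartheta\delta+o(\delta)$ apart. Since
$\Phi_{x_2}^{s_2+\delta}=\Phi_{x_2}^{s_2}\circ\Phi_{x_2}^{\delta}$, it follows
that $|\partial_1\sigma\pm\partial_2\sigma|\leq\vartheta$ for one choice of
sign. So the Jacobian is at most $2e^{-\kappa|s_1|}$, and~\eqref{decay} is
proved. In particular, the $\Omega_k$ are uniformly bounded.

Suppose that the second assertion in~\eqref{goal} fails. After passing to a
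subsequence, there are $\epsilon>0$ and simplices $\sigma_k\colon D\to Y_k$,
with vertices $x_{0,k},\ldots,x_{n,k}$, such that
$|\int_D\sigma_k^*\omega|\geq v_n+2\epsilon$. By~\eqref{decay} there is an $R$,
independent of $k$, such that on the box $D_R=\{s\in D:\max_j|s_j|\leq R\}$ we
have
\begin{equation}\label{box}
\Bigl|\int_{D_R}\sigma_k^*\omega\Bigr|\geq v_n+\epsilon \ .
\end{equation}
The point $o_k=\sigma_k(0)$ then lies within distance $nR$ of the support of
$\omega$. Consequently there are radii $r_k\to\infty$ such that the ball of
radius $r_k$ about $o_k$ has constant curvature $-1$. Geodesics in $Y_k$ are
unique, so this ball is isometric to a ball in $\HH^n$. We identify the two,
sending $o_k$ to a fixed point $o$.

Let $x'_{j,k}$ be the point of $[o_k,x_{j,k}]$ at distance
$\min\{r_k/2,d(o_k,x_{j,k})\}$ from $o_k$. Passing to a further subsequence, we
may assume that $x'_{j,k}$ converges to a point
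$\xi_j\in\HH^n\cup\partial\HH^n$. We may also assume that the lifts of $\phi$
converge locally uniformly to a function $\phi_\infty\colon\HH^n\to[0,1]$. By
convexity of the metric, the segment $[y,x_{j,k}]$ passes within distance
$d(o_k,y)$ of $x'_{j,k}$. Therefore $\Phi^s_{x_{j,k}}(y)$ converges to
$\Phi^s_{\xi_j}(y)$, uniformly for bounded $y$ and $s$. Here, if $\xi_j$ is an
ideal point, $\Phi^s_{\xi_j}$ moves points a distance $s$ along the rays to
$\xi_j$. The segments $[x_{0,k},x_{1,k}]$ pass through $o_k$, and converge to
$[\xi_0,\xi_1]$. Thus $\sigma_k$ converges uniformly on $D_R$ to the map
$\sigma_\infty$ defined in the same way from $\xi_0,\ldots,\xi_n$.

The $\sigma_k$ are uniformly Lipschitz, so their Jacobians converge weakly, and
$$
\int_{D_R}\sigma_k^*\omega\longrightarrow
\int_{D_R}\sigma_\infty^*(\phi_\infty\,d\!\vol) \ .
$$
The image of $\sigma_\infty$ lies in the geodesic simplex spanned by the
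$\xi_j$. If this simplex is degenerate, the limit is zero. If not,
$\sigma_\infty$ is injective on the set of active points, as one sees in the
Klein model, and its Jacobian vanishes almost everywhere off that set. In
either case the limit has absolute value at most $v_n$,
contradicting~\eqref{box}.
\end{proof}

\begin{cor}\label{c:volume}
For all $g,h\geq 2$, the Einstein surface bundles of Theorem~\ref{t:einstein}
satisfy
$$
\lim_{k\to\infty}\frac{\|X_k\|}{\chi(X_k)}=\frac{4\pi^2}{3v_4} \ .
$$
In particular, any constant $c$ for which~\eqref{upper} holds for Einstein
surface bundles satisfies $c\geq\pi^2/(3v_4)>12$, even if $g$ and $h$ are
fixed.
\end{cor}
\begin{proof}
Combine Proposition~\ref{p:link} with Theorems~\ref{t:einstein}
and~\ref{t:limit}, and use $\|F\|\cdot\|B\|=4\chi(X_k)$ and
$v_4=0.2688\ldots$
\end{proof}

\begin{rem}
Surface bundles with $\|X\|>6\chi(X)$ were first found by Bucher and
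Campagnolo~\cite{BC}, among ramified coverings with non-zero signature. Our
bundles have the same genera, Euler characteristic and signature as
$F\times B$, yet for large $k$ their simplicial volumes are more than eight
times that of $F\times B$.
\end{rem}

We have not decided whether a surface bundle can be hyperbolic, nor whether
there is one without any Einstein metric. Corollaries~\ref{c:weyl}
and~\ref{c:volume} show that neither the Weyl curvature of Einstein metrics nor
the simplicial volume separates surface bundles from hyperbolic manifolds by a
definite gap.

\end{document}
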